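\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}

\title{Detailed balance for the infinite volume $\Phi^4_3$ dynamics at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
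\maketitle

\begin{abstract}
We study the invariant measures of the dynamical $\Phi^4_3$ model on all of $\R^3$, for arbitrary values of the coupling and of the mass. This includes the critical point and the low temperature region, where uniqueness is not expected. We prove that every invariant measure which is periodic in space is reversible, and that every long-time limit point of a spatially periodic law is such a measure. This extends Holley's theorem for lattice spin systems to a singular SPDE. The main tool is the exponential change of unknown with which a large potential is removed from the heat equation in \cite{HPP}.
\end{abstract}

\section{Introduction}

The stochastic quantisation equation of the $\Phi^4_3$ field theory is
\begin{equation}\label{e:orig}
\partial_t\Phi=\Delta\Phi-\lambda\Phi^3+(\infty-m)\Phi+\xi\;,
\end{equation}
where $x\in\R^3$, $\lambda>0$, $m\in\R$, $\xi$ is a space-time white noise and $\infty$ stands for a renormalisation constant. Local solutions on a torus were built in \cite{Hai14}, and global bounds were obtained in \cite{MW17,GH19,MoW20}. The Markov process on $\R^3$ was constructed by Duch, Hairer, Yi and Zhao \cite{DHYZ}. Since \eqref{e:orig} is formally a Langevin equation, its invariant measures ought to be states of thermal equilibrium. In infinite volume this is not automatic, because a stationary current could be sustained from infinity.

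The available results proceed through uniqueness. It is shown in \cite{DHYZ} that there is only one invariant measure when the coupling is small. In two dimensions, Bauerschmidt, Dagallier and Weber \cite{BDW} proved the same whenever the susceptibility is finite, using the logarithmic Sobolev inequality of \cite{BD}; see \cite{AKR} for earlier work. In these regimes the invariant measure is the limit of the finite volume equilibrium measures. For very negative $m$, however, the symmetry $\Phi\mapsto-\Phi$ is broken \cite{FSS,CGW} and one expects several invariant measures. The problem of relating invariant measures to Gibbs states is raised in \cite[Remark~1.6]{DHYZ}, where the passage from the former to the latter is singled out as the harder direction.

On a lattice, the answer goes back to Holley \cite{Hol}: every translation invariant stationary measure of a stochastic Ising model is reversible, whatever the temperature. This was extended to lattice diffusions in \cite{HS81,Fri,BRW}, a setting in which reversibility is equivalent to the Gibbs property \cite{DR,HS81}. These proofs differentiate the entropy of the marginal in a box relative to an explicit Gibbs density. The $\Phi^4_3$ measure is singular with respect to the free field, and no such density is at hand. We show here that Holley's theorem nevertheless holds for \eqref{e:orig}, for all $\lambda$ and $m$.

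\begin{remark}
Two limitations should be kept in mind. Equilibrium is understood here as detailed balance; we do not formulate or prove DLR equations. Also, as in Holley's theorem, exact detailed balance is obtained under a spatial symmetry assumption. On the lattice this assumption can be removed in dimensions one and two \cite{HS77}, but we do not know of such a result in dimension three. Theorem~\ref{th:general} gives what we can prove without it.
\end{remark}

Our approach rests on the fact that the difference of two solutions to \eqref{e:orig} solves a heat equation with a singular random potential. Hairer, Pardoux and Piatnitski \cite{HPP} treat such an equation by dividing out the exponential of explicit correctors. This leaves coefficients which can be multiplied with the unknown by Young's theorem, and whose polynomial growth is beaten by time-dependent exponential weights. That idea was carried over to the parabolic Anderson model in \cite{HL}. The version of the transform adapted to $\Phi^4_3$ is due to Jagannath and Perkowski \cite{JP}, who worked on a fixed torus; we rederive it with local bounds.

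From the transform we obtain a bound on the speed of propagation and an entropy bound proportional to the volume. In two dimensions, estimates of these two kinds are the inputs of \cite{BDW}, where they are combined with a uniform logarithmic Sobolev inequality. That inequality fails at low temperature. We replace it by Proposition~\ref{prop:diss}, which bounds the defect in detailed balance by the dissipation of entropy. No correlation inequality is used.

\subsection{The dynamics}

Rescaling reduces us to $\lambda=1$, which we assume from now on. Write $\CL=\partial_t-\Delta$ and $\T_L=\R^3/L\Z^3$ for integer $L$. Let $\xi^L$ be the periodic extension of the restriction of $\xi$ to $\R\times[-L/2,L/2)^3$. On $\T_L$, equation \eqref{e:orig} is the limit of
\begin{equation}\label{e:moll}
\CL\Phi_\eps=-\Phi_\eps^3+(3C_1-9C_2-m)\Phi_\eps+\xi_\eps\;,
\end{equation}
where $\xi_\eps$ is the noise mollified at scale $\eps$. The constants $C_1,C_2$ depend on $\eps$ but not on $L$, and are specified in Section~\ref{sec:corr}. We rely on two known results.

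\begin{proposition}\label{prop:torus}
If the (possibly random) initial conditions $\Phi_\eps(0)$ converge in probability in $\CC^{-3/5}(\T_L)$, then the solutions to \eqref{e:moll} converge in probability in that space, locally uniformly over $t>0$. The limit is an adapted measurable function of the limiting initial condition and of the noise. It defines a Markov semigroup $P^L_t$, which has a reversible probability measure $\nu_L$.
\end{proposition}

The convergence is proved in \cite{Hai14,MW17}. The measure $\nu_L$ is the $\Phi^4_3$ measure on $\T_L$. It is reversible because the stationary process is a limit of reversible finite-dimensional ones; see \cite{HM,ZZ} and, for general parameters, \cite[Sec.~6.4]{CGW}.

\begin{proposition}[{\cite[Thm~2.5 and Remark~1.1]{DHYZ}}]\label{prop:space}
There are a weighted H\"older--Besov space $\CE$ of distributions on $\R^3$ and an adapted solution map $\phi\mapsto\Phi(\phi;t)$ for \eqref{e:orig}. This map defines a Feller semigroup $P_t$ on $\CE$ which commutes with translations, and the measures $P_t(\phi,\cdot)$ with $\phi\in\CE$ and $t\ge1$ form a tight family. For $t>0$, $\Phi(\phi;t)$ is the limit in probability as $L\to\infty$ of solutions on $\T_L$ driven by $\xi^L$.
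\end{proposition}

The counterterms of \cite{DHYZ} are computed on $\T_L$. In our convention, the periodic solutions in the last sentence therefore have masses $m_L\to m$.

\subsection{Statement of the result}

An \emph{observable} is a function $G(\phi)=g(\phi(\psi_1),\dots,\phi(\psi_n))$ with $\psi_i\in\CC_0^\infty(\R^3)$, $g$ Lipschitz and $|g|\le1$. We set $G_x(\phi)=G(\phi(\cdot+x))$. A probability measure $\pi$ on $\CE$ is \emph{reversible} if $\pi(G\,P_tF)=\pi(F\,P_tG)$ for all observables $F,G$ and all $t>0$. Fix a lattice $\Gamma\subset\R^3$ of rank three. We call $\pi$ \emph{periodic} if it is preserved by the translations in $\Gamma$; in particular, translation invariant measures are periodic.

\begin{theorem}\label{th:main}
Let $m\in\R$ and let $\pi$ be a periodic probability measure on $\CE$.
\begin{enumerate}
\item If $\pi$ is invariant for $P_t$, then it is reversible.
\item In general, every weak limit point of $\pi P_t$ as $t\to\infty$ is invariant and reversible.
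\end{enumerate}
\end{theorem}

For an arbitrary invariant measure, detailed balance holds asymptotically at almost all locations.

\begin{theorem}\label{th:general}
Let $m\in\R$ and let $\pi$ be any invariant probability measure for $P_t$. Then, for all observables $F,G$ and all $T>0$,
\[
\lim_{L\to\infty}\frac1{L^3}\sum_{x\in\Gamma\cap[-L,L]^3}\bigl|\pi(G_x\,P_TF_x)-\pi(F_x\,P_TG_x)\bigr|=0\;.
\]
\end{theorem}

Theorem~\ref{th:main} excludes persistent oscillations and gives a decomposition into pure phases.

\begin{corollary}\label{cor:main}
Let $\pi$ be periodic. If $\pi P_T=\pi$ for one $T>0$, then $\pi$ is invariant. In that case, almost every component of its ergodic decomposition under $\Gamma$ is itself invariant and reversible.
\end{corollary}

To prove these results we write
\begin{equation}\label{e:ansatz}
\Phi=X+\omega+e^{-3Y}v\;,
\end{equation}
where $X$ is Gaussian, and the two correctors $Y$ and $\omega$ are stationary local functions of the noise. They are chosen so that $v$ solves
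\begin{equation}\label{e:v}
\CL v=\CN(v):=B\cdot\nabla v-a\,v^3+Z_2v^2+Z_1v+Z_0\;,\qquad a>0\;,
\end{equation}
in which every product is classically defined. The theorems then follow from three claims.
\begin{enumerate}
\item A change made at distance $R$ has a negligible effect on a solution within a fixed time, as $R\to\infty$.
\item On $\T_L$, the entropy relative to $\nu_L$ is $O(L^3)$ at time $2$, for every initial law. The dissipation per unit volume must therefore eventually be small.
\item The dissipation controls the average defect in detailed balance.
\end{enumerate}
Section~\ref{sec:bounds} constructs the correctors and bounds the solutions to \eqref{e:v}. Section~\ref{sec:final} proves the three claims and concludes.

\begin{remark}
Constants implicit in $\lesssim$ never depend on $\eps$, on $L$, or on initial conditions. We write $H(\cdot|\cdot)$ for relative entropy.
\end{remark}

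\section{Estimates of the correctors and of $v$}\label{sec:bounds}

\subsection{Parabolic H\"older spaces and the heat operator}

For $z=(t,x)$ put $|z|=|t|^{1/2}\vee|x|$. Let $Q_r(z)$ be the open ball for this distance, $Q_r=Q_r(0)$, and let $B_R(x)$ be the Euclidean ball in $\R^3$.

Let $S\subset\R^4$ be open. For $\gamma\in(0,2)\setminus\{1\}$, $\|f\|_{\gamma;S}$ denotes the usual parabolic H\"older norm, with increments taken over distances at most $1$. For $\gamma\in(-2,0)$ we set
\[
\|f\|_{\gamma;S}=\sup\sigma^{-\gamma}|\langle f,\varphi_z^\sigma\rangle|\;.
\]
Here $\varphi^\sigma_z$ is the parabolic rescaling to $Q_\sigma(z)$, with preserved integral, of a function $\varphi$ supported in $Q_1$ with two derivatives bounded by $1$. The supremum is over such $\varphi$, over $\sigma\le1$ and over $Q_\sigma(z)\subset S$. The corresponding spaces are $\CC^\gamma(S)$, and we omit $S$ when $S=\R^4$. We write $S'\subset_dS$ if $S'$ is at distance at least $d$ from $S^c$.

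\begin{proposition}\label{prop:basic}
Let $S'\subset_dS$. The following hold, with constants depending on $d$.
\begin{itemize}
\item[(a)] If $\gamma_1\le\gamma_2$ and $\gamma_1+\gamma_2>0$, then $\|fg\|_{\gamma_1;S'}\lesssim\|f\|_{\gamma_1;S}\|g\|_{\gamma_2;S}$.
\item[(b)] One has $\|f\|_{7/5;S'}\lesssim\|\CL f\|_{-3/5;S}+\sup_S|f|$. For $A\ge1$,
\[
\|(\CL+A)^{-1}f\|_{7/5}+A^{1/10}\|(\CL+A)^{-1}f\|_{6/5}\lesssim\|f\|_{-3/5}\;.
\]
\item[(c)] For $\gamma\in(-2,0)$, multiplication by $\mathbf 1_{t>s}$ is bounded on $\CC^\gamma$, and no nonzero element of $\CC^\gamma_\loc$ is supported on $\{t=s\}$.
\end{itemize}
\end{proposition}

\begin{proof}
These are standard; see \cite[Prop.~4.14, Sec.~5, Prop.~6.9]{Hai14}. The dependence on $A$ arises because $(\CL+A)^{-1}$ has norm $O((4^j+A)^{-1})$ on the $j$th parabolic Littlewood--Paley block.
\end{proof}

We measure the coefficients of an equation of the form \eqref{e:v} by
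\[
M(S)=1+\|B\|_{-1/10;S}+\sum_{i=0}^2\|Z_i\|_{-3/5;S}+\sup_S\,(a+a^{-1})\;.
\]
By (a), $\CN$ maps $\CC^{6/5}_\loc$ into $\CC^{-3/5}_\loc$. A \emph{solution} on $S$ is an element of $\CC^{6/5}_\loc(S)$ satisfying the equation in the sense of distributions. By (b), it belongs to $\CC^{7/5}_\loc(S)$. By (c), two solutions on adjacent time intervals, which are $\CC^{6/5}$ up to the common endpoint and agree there, concatenate to a solution.

\subsection{Bounds and convergence of the correctors}\label{sec:corr}

Let $K$ be a truncated heat kernel as in \cite[Sec.~5]{Hai14}. It vanishes for negative times, and $\CL K=\delta+\hat K$ with $\hat K$ smooth. We take $K$ to be the parabolic rescaling of a fixed such kernel, supported in $Q_\varrho$ with $\varrho\le1/4$. Dropping the index $\eps$, set
\begin{gather*}
X=K*\xi_\eps\;,\qquad X_2=X^2-C_1\;,\qquad X_3=X^3-3C_1X\;,\\
Y=K*X_2\;,\qquad W=K*X_3\;,\qquad C_1=\E X^2\;,\qquad C_2=\E[X_2Y]\;.
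\end{gather*}
A change of $\varrho$ only shifts the origin of $m$.

Write $\delta_zf=f-f(z)$, and say that a family $f_z$ is $O(\gamma)$ if $|\langle f_z,\varphi_z^\sigma\rangle|\lesssim\sigma^\gamma$ locally uniformly. Put $\kappa=1/100$. The convergence of the renormalised model \cite[Thm~10.22]{Hai14} gives
\begin{equation}\label{e:model}
\begin{gathered}
X=O(-\tfrac12-\kappa)\;,\quad X_2=O(-1-2\kappa)\;,\quad W\in\CC_\loc^{1/2-3\kappa}\;,\quad Y\in\CC_\loc^{1-2\kappa}\;,\\
X\delta_zW=O(-4\kappa)\;,\qquad X_2\delta_zY-C_2=O(-4\kappa)\;,\\
X_2\delta_zW-3C_2X=O(-\tfrac12-5\kappa)\;,
\end{gathered}
\end{equation}
as well as bounds on $\xi_\eps$ and $X_3$ in spaces of negative regularity. The constants in these bounds have moments of all orders uniformly in $\eps$, and all these objects converge as $\eps\to0$ in the corresponding norms. Since they are local functions of the noise, this applies equally on $\R^3$ and on $\T_L$.

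Define
\begin{gather*}
\Theta=|\nabla Y|^2-C_2\;,\qquad J=3e^{3Y}(X_2W-3C_2X-3C_2W)\;,\qquad y=K*J\;,\\
b=3e^{3Y}W\;,\qquad y'=\nabla y-b\nabla Y\;,\qquad \omega=e^{-3Y}y-W\;.
\end{gather*}
Let $\Phi_\eps$ solve \eqref{e:moll} and put $u=\Phi_\eps-X+W$. Then
\[
\CL u=-(3X_2+9C_2)u+3X_2W-9C_2X+9C_2W+\mathcal R\;,
\]
where
\[
\mathcal R=-3X(u-W)^2-(u-W)^3-m(X+u-W)+\hat K*(X_3-\xi_\eps)\;.
\]
Multiplication by $e^{3Y}$ removes the potential $X_2$. Indeed, $V=e^{3Y}u$ satisfies
\[
\CL V=-6\nabla Y\cdot\nabla V+(9\Theta+3\hat K*X_2)V+J+6C_2b+e^{3Y}\mathcal R\;.
\]
The function $v=V-y$ is the one in \eqref{e:ansatz}. Since $\nabla Y\cdot\nabla y-C_2b=b\Theta+\nabla Y\cdot y'$, it solves \eqref{e:v} with
\begin{equation}\label{e:coeff}
\begin{aligned}
B&=-6\nabla Y\;,\qquad a=e^{-6Y}\;,\qquad Z_2=-3e^{-3Y}(X+\omega)\;,\\
Z_1&=9\Theta+3\hat K*X_2-6X\omega-3\omega^2-m\;,\\
Z_0&=(9\Theta+3\hat K*X_2)y-6b\Theta-6\nabla Y\cdot y'-\hat K*J\\
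&\qquad-e^{3Y}\bigl(3X\omega^2+\omega^3+m(X+\omega)-\hat K*(X_3-\xi_\eps)\bigr)\;.
\end{aligned}
\end{equation}
Adding a force $f$ to the right hand side of \eqref{e:moll} adds $e^{3Y}f$ to $Z_0$.

\begin{lemma}\label{lem:coeff}
As $\eps\to0$, the coefficients \eqref{e:coeff} converge in probability, locally in the norms that make up $M$, and $Y,\omega$ converge locally uniformly. The limits are stationary and adapted, and their restrictions to $S$ depend only on the noise within distance $1$ of $S$. For every $p$, one has $\E M(Q_1)^p<\infty$ provided that $\varrho$ is small enough.
\end{lemma}

\begin{proof}
We first bound the products which are not covered by Proposition~\ref{prop:basic}(a). The identity
\[
\Theta=(X_2\delta_zY-C_2)+\delta_zY\,\hat K*X_2-\tfrac12\CL(\delta_zY)^2
\]
and \eqref{e:model} show that $\Theta\in\CC_\loc^{-4\kappa}$. Similarly, $XW=X\delta_zW+W(z)X$ belongs to $\CC_\loc^{-1/2-\kappa}$.

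The germs $I_z=W(z)^2X+2W(z)X\delta_zW$ satisfy $I_z(z)=(XW^2)(z)$ and
\[
I_z-I_{z'}=(W(z)-W(z'))^2X+2(W(z)-W(z'))X\delta_zW\;.
\]
Both terms have positive total homogeneity. The reconstruction theorem \cite[Thm~3.10]{Hai14} therefore gives $XW^2\in\CC_\loc^{-1/2-\kappa}$.

Next, put $g=3e^{3Y}$ and
\[
J_z=b(z)X_2+g(z)(X_2\delta_zW-3C_2X)+3b(z)(X_2\delta_zY-C_2)\;.
\]
Then $J_z(z)=J(z)$. Writing $[f]=f(z)-f(z')$, we have
\begin{align*}
J_z-J_{z'}&=\bigl([g][W]+W(z')([g]-3g(z')[Y])\bigr)X_2\\
&\qquad+[g](X_2\delta_zW-3C_2X)+3[b](X_2\delta_zY-C_2)\;.
\end{align*}
Each of the three terms has total homogeneity at least $\frac12-7\kappa>0$. By reconstruction, $J-J_z=O(\frac12-7\kappa)$, and hence
\[
J-b(z)X_2=O(-\tfrac12-5\kappa)\;.
\]
In particular $J\in\CC_\loc^{-1-2\kappa}$ and $y\in\CC_\loc^{1-2\kappa}$.

To bound $y'$, decompose $K=\sum_nK_n$ into pieces at scales $2^{-n}$. Then $y'=\sum_ny_n'$ with $y_n'(z)=\langle J-b(z)X_2,\nabla K_n(z-\cdot)\rangle$, so that $|y_n'|\lesssim2^{-n(1/2-5\kappa)}$. For $d=|z-z'|\le2^{-n}$, varying the kernel and the factor $b$ separately gives
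\[
|y_n'(z)-y_n'(z')|\lesssim d\,2^{n(1/2+5\kappa)}+d^{1/2-3\kappa}2^{2\kappa n}\;.
\]
Summing over $n$ yields $y'\in\CC_\loc^{1/2-5\kappa}$.

Now expand $X\omega$ and $X\omega^2$ in terms of $X$, $XW$, $XW^2$ and $e^{-3Y}y$. Every remaining product in \eqref{e:coeff} is covered by Proposition~\ref{prop:basic}(a). The same estimates applied to differences give the convergence. Stationarity, adaptedness and locality are inherited from $K$.

We have also shown that $M(Q_1)\lesssim N^{k_0}\exp(k_0\sup_{Q_3}|Y|)$, where $N$ has moments of all orders and $k_0$ is a numerical constant. By scaling, the limiting field $Y$ has the law of $\varrho Y_1(t/\varrho^2,x/\varrho)$, where $Y_1$ corresponds to $\varrho=1$. The field $Y_1$ is stationary, continuous and in the second Wiener chaos, so $\sup_{Q_1}|Y_1|$ has some finite exponential moment. Covering $Q_{3/\varrho}$ by unit balls, we find that $\E\exp(2pk_0\sup_{Q_3}|Y|)<\infty$ for small $\varrho$.
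\end{proof}

All the exponents of $M$ appearing below are numerical constants, independent of $K$. We fix $p$ much larger than all of them, and then fix $\varrho$ as in the lemma. From now on $X,Y,\omega$ and the coefficients denote the limits. We take $L$ large enough that their law on a unit ball is the same on $\T_L$ as on $\R^3$.

\subsection{Bounds on solutions}

The next estimate is of the same nature as the space-time localisation bound of \cite{MoW20}. We need it for arbitrary coefficients, not only those in \eqref{e:coeff}.

\begin{proposition}\label{prop:apriori}
There is a numerical constant $k$ with the following property. If $q$ solves an equation of the form \eqref{e:v} on $S$ and $S'\subset_dS$, then $\|q\|_{7/5;S'}\le C(d)M(S)^k$.
\end{proposition}

\begin{proof}
Write $M=M(S)$. For $z=(t,x)$ and $r\le1$ with $Q_r(z)\subset S$, set $q_{z,r}(s,x')=r\,q(t+r^2s,x+rx')$. On $Q_1$ this function solves an equation of the form \eqref{e:v}. Its cubic coefficient $\bar a$ lies in $[1/M,M]$, and the norms of its other coefficients are $O(r^{2/5}M)$.

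Suppose that $\|q_{z,r}\|_{7/5;Q_1}\le A$ for some $A\ge1$, and that $r^{2/5}MA^2\le c$ for a small constant $c$. We claim that
\begin{equation}\label{e:improve}
\|q_{z,r}\|_{7/5;Q_{1/2}}\le C'M^{5/2}\;,
\end{equation}
with $C'$ independent of $A$. Let $h$ be the sum of the terms other than the cubic one, multiplied by a cutoff equal to $1$ on $Q_{7/8}$. Then $\|h\|_{-3/5}\lesssim c$, so $e=(\CL+1)^{-1}h$ satisfies $\|e\|_{7/5}\le1$. On $Q_{7/8}$, the function $g=q_{z,r}-e$ solves
\[
\CL g=-\bar a(g+e)^3+e\;.
\]
Hence $\operatorname{sign}(g)\CL g\le-|g|^3/(16M)$ wherever $|g|\ge4M^{1/3}$. Let $\zeta$ be a fixed smooth function, positive in $Q_{7/8}$ and zero on its boundary. Since $\CL\zeta^{-1}\ge-C\zeta^{-3}$, a large multiple of $M^{1/2}\zeta^{-1}$ is a supersolution. The maximum principle gives $|g|\lesssim M^{1/2}$ on $Q_{3/4}$. There $|\CL g|\lesssim M^{5/2}$, and \eqref{e:improve} follows from Proposition~\ref{prop:basic}(b).

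By covering, there is a numerical constant $C''$ such that
\[
\|q_{z,2r}\|_{7/5;Q_1}\le C''\sup_{z'\in Q_{2r}(z)}\|q_{z',r}\|_{7/5;Q_{1/2}}\;.
\]
Set $A=1+C'C''M^{5/2}$ and $r_0=(c/(MA^2))^{5/2}$, and fix a compact set $S_0\subset S$. Consider the statement that $\|q_{z,r}\|_{7/5;Q_1}\le A$ whenever $Q_{2r}(z)\subset S_0$. It holds for all sufficiently small $r$, since $q\in\CC^{7/5}_\loc$. By \eqref{e:improve} and the last display, it passes from $r$ to $2r$ as long as $r\le r_0$. It therefore holds for $r=r_0\wedge(d/4)$, whatever $S_0$ is. Undoing the scaling gives $\|q\|_{7/5;S'}\lesssim Ar^{-12/5}$.
\end{proof}

\begin{lemma}\label{lem:ivp}
Consider an equation of the form \eqref{e:v} on $\T_L$, with $M$ locally finite. For every $s$ and every $q_0\in\CC^{7/5}(\T_L)$, there is a unique solution on $[s,\infty)$ with $q(s)=q_0$. It is $\CC^{7/5}$ up to time $s$ and continuous in the coefficients. Its restriction to $[s,t]$ depends only on $q_0$ and on the coefficients before time $t$.
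\end{lemma}

\begin{proof}
By Proposition~\ref{prop:basic}(c), the problem is equivalent to
\[
q=e^{(t-s)\Delta}q_0+\CL^{-1}(\mathbf 1_{t>s}\CN(q))\;.
\]
The last term lies in $\CC^{7/5}$ and vanishes before time $s$. Its $\CC^{6/5}$ norm on $[s,s+\tau]$ thus carries a factor $\tau^{1/10}$. Picard iteration gives all the claims on an interval whose length depends only on $\|q_0\|_{7/5}$ and $M$.

To exclude explosion, take a time $t_1$ of existence, and multiply $B$ and the $Z_i$ by $\mathbf 1_{t<t_1}$. This changes $M$ by a bounded factor. After time $t_1$ the modified equation reads $\CL q=-aq^3$, so its solution is global. Proposition~\ref{prop:apriori} then bounds $\|q(t_1)\|_{7/5}$, locally uniformly over $t_1>s$.
\end{proof}

We now connect \eqref{e:v} with the processes of the introduction. The fields $\Phi$ and $v$ are always related by \eqref{e:ansatz}.

\begin{lemma}\label{lem:ident}
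\begin{itemize}
\item[(i)] For the processes of Propositions~\ref{prop:torus} and~\ref{prop:space}, with any initial condition, $v$ is almost surely a solution to \eqref{e:v} for $t>0$.
\item[(ii)] If $v$ solves \eqref{e:v} on $[s,\infty)\times\T_L$ with $v(s)\in\CC^{7/5}$, then $\Phi$ is the solution of Proposition~\ref{prop:torus} started from $\Phi(s)$.
\item[(iii)] On $\T_L$, let $f$ be continuous, adapted and supported in $1\le t\le2$. Let $\Phi^f$ be the solution map applied to $(\Phi(0),\xi+f)$, and define $v^f$ from it using the correctors of $\xi$. Then $v^f=v$ for $t\le1/2$, and $\CL v^f=\CN(v^f)+e^{3Y}f$ for $t>0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) On $\T_L$, pass to a subsequence $\eps\to0$ along which the coefficients and $\Phi_\eps$ converge almost surely. By Proposition~\ref{prop:apriori}, the $v_\eps$ are precompact in $\CC^{6/5}_\loc$ on $\{t>0\}$. Every limit point solves \eqref{e:v} and equals $v$. On $\R^3$ the same argument applies as $L\to\infty$. Indeed, on a given compact set the coefficients for $\xi^L$ and $\xi$ coincide for large $L$, apart from the vanishing effect of $m_L-m$.

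(ii) Solve the equation with mollified coefficients from $v_\eps(s)=v(s)$. By Lemma~\ref{lem:ivp}, $v_\eps\to v$. The corresponding $\Phi_\eps$ solves \eqref{e:moll}. Moreover $\Phi_\eps(s)\to\Phi(s)$ in $\CC^{-3/5}(\T_L)$, because the Gaussian field $X(s)$ converges in that space. Now apply Proposition~\ref{prop:torus}.

(iii) By Girsanov's theorem, the law of $(\Phi(0),\xi+f)$ is absolutely continuous with respect to that of $(\Phi(0),\xi)$. The solutions to \eqref{e:moll} with noise $\xi_\eps+f_\eps$ therefore converge in probability to $\Phi^f$. Since $f_\eps\to f$ uniformly, the argument for (i) applies.
\end{proof}

\section{Proof of the main result}\label{sec:final}

We begin with a deterministic statement about linear equations. As in \cite[Sec.~3]{HPP}, a weight which is exponential in space and deteriorates in time absorbs the polynomial size of the coefficients.

\begin{theorem}\label{th:linear}
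Let $T>0$, let $R$ be large in terms of $T$, and put $S=(0,T+1)\times B_R(0)$. Let $q\in\CC^{6/5}(S)$ vanish for $t\le1/2$ and solve
\[
\CL q=B\cdot\nabla q+Uq\;,\qquad\text{where}\quad\|B\|_{-1/10;S}+\|U\|_{-3/5;S}\le R^{1/40}\;.
\]
Then $|q(t,0)|\le e^{-\sqrt R/3}\|q\|_{6/5;S}$ for $t\le T$.
\end{theorem}

\begin{proof}
Put $A=\sqrt R$, $\psi(x)=(1+|x|^2)^{1/2}$ and $\bar q=e^{-At-\psi}q$. Then $(\CL+A)\bar q=\bar B\cdot\nabla\bar q+\bar U\bar q$, where
\[
\bar B=B+2\nabla\psi\;,\qquad\bar U=U+B\cdot\nabla\psi+\Delta\psi+|\nabla\psi|^2
\]
have norms $O(R^{1/40})$. Let $\zeta$ be a cutoff with derivatives bounded independently of $R$. We choose it equal to $1$ on $\{t\le T+\frac58,\ |x|\le R-2\}$, and to $0$ if $t\ge T+\frac34$ or $|x|\ge R-1$. The compactly supported function $\zeta\bar q$ solves the same equation as $\bar q$, with the additional source
\[
h=(\CL\zeta-\bar B\cdot\nabla\zeta)\bar q-2\nabla\zeta\cdot\nabla\bar q\;.
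\]
Near the support of $h$, either $t>T+\frac12$ or $|x|>R-3$. Hence
\[
\|h\|_{-3/5}\lesssim R\,(e^{-A(T+1/2)}+e^{-R})\|q\|_{6/5;S}\;.
\]
Proposition~\ref{prop:basic} gives
\[
\|\zeta\bar q\|_{6/5}\lesssim R^{-1/20}\bigl(R^{1/40}\|\zeta\bar q\|_{6/5}+\|h\|_{-3/5}\bigr)\;,
\]
and the first term on the right is absorbed for large $R$. For $t\le T$ we conclude that $|q(t,0)|\lesssim R\,(e^{-A/2}+e^{AT-R})\|q\|_{6/5;S}$.
\end{proof}

This yields the first of our three claims. For a small numerical constant $\delta>0$, consider the event
\[
\Omega_x(T,R)=\bigl\{M\bigl((0,T+2)\times B_R(x)\bigr)>R^\delta\bigr\}\;.
\]
It depends only on the noise in $\R\times B_{R+1}(x)$. By Lemma~\ref{lem:coeff} and the choice of $p$,
\begin{equation}\label{e:bad}
\P(\Omega_x(T,R))\lesssim(T+2)R^{3-p\delta}\to0\qquad\text{as }R\to\infty\;.
\end{equation}

\begin{corollary}\label{cor:local}
Let $R$ be large in terms of $T$, and suppose that $\Omega_x(T,R)$ does not occur. If $v$ and $v'$ solve \eqref{e:v} on $(0,T+2)\times B_R(x)$ and agree there for $t\le1$, then $|\Phi-\Phi'|\le e^{-\sqrt R/5}$ on $(0,T]\times B_{R/4}(x)$.
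\end{corollary}

\begin{proof}
By Proposition~\ref{prop:apriori}, both solutions are $O(R^{k\delta})$ in $\CC^{7/5}$ on $(\frac12,T+\frac32)\times B_{R-1}(x)$. Their difference solves the equation of Theorem~\ref{th:linear} with
\[
U=Z_1+Z_2(v+v')-a(v^2+vv'+v'^2)\;,
\]
whose norm is $O(R^{(2k+1)\delta})$. Choose $\delta$ with $(2k+1)\delta<1/40$. Shift time by $1/2$, and apply the theorem with radius $R/2$ around each point of $B_{R/4}(x)$. Finally use $\Phi-\Phi'=a^{1/2}(v-v')$.
\end{proof}

The second claim is proved by coupling through a change of measure, in the spirit of \cite{ATW}. Interpolating linearly between two solutions would require a force containing the distribution $Z_2$, and so would have infinite cost. We avoid this by inserting the interpolation parameter into the equation for their difference.

\begin{proposition}\label{prop:entropy}
There is a constant $C$ such that $H(\mu P_2^L|\nu_L)\le CL^3$ for all large $L$ and all initial laws $\mu$.
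\end{proposition}

\begin{proof}
Let $\Phi^0$ and $\Phi^1$ be driven by the same noise, with initial laws $\nu_L$ and $\mu$. For every $w\in\CC^{6/5}_\loc$,
\[
\CN(v^1+w)-\CN(v^1)=B\cdot\nabla w-aw^3+\tilde Z_2w^2+\tilde Z_1w\;,
\]
where $\tilde Z_2=Z_2-3av^1$ and $\tilde Z_1=Z_1+2Z_2v^1-3a(v^1)^2$. Fix a smooth function $\theta(t)\in[0,1]$, equal to $1$ for $t\le1$ and to $0$ for $t\ge3/2$. The difference $v^0-v^1$ solves
\begin{equation}\label{e:q}
\CL q=B\cdot\nabla q-aq^3+\theta\tilde Z_2q^2+\tilde Z_1q
\end{equation}
for $0<t\le1$. By Lemma~\ref{lem:ivp}, it extends to an adapted solution $q$ of \eqref{e:q} for all $t>0$.

Multiplying \eqref{e:q} by $\theta$ shows that $\bar v=v^1+\theta q$ satisfies
\[
\CL\bar v=\CN(\bar v)+e^{3Y}f\;,\qquad f=e^{-3Y}\bigl(\theta'q+a(\theta^3-\theta)q^3\bigr)\;.
\]
The distributional terms have cancelled exactly. The force $f$ is continuous, adapted and supported in $1\le t\le3/2$.

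We apply Proposition~\ref{prop:apriori} first to $v^1$, which bounds the $\tilde Z_i$, and then to \eqref{e:q}, whose cubic term has kept its full strength. This bounds $|f(t,x)|$ by a numerical power of $M((0,3)\times B_3(x))$. Hence $\E\|f\|_{L^2}^2\lesssim L^3$.

Since $\bar v=v^0$ for $t\le1$, Lemma~\ref{lem:ident}(iii) and uniqueness identify $\bar v$ with the transform of the solution driven by $\xi+f$ from $\Phi^0(0)$. Since $\bar v=v^1$ for $t\ge3/2$, the time-$2$ solution map sends $(\Phi^0(0),\xi+f)$ to $\Phi^1(2)$, whose law is $\mu P^L_2$. The same map sends $(\Phi^0(0),\xi)$ to a variable with law $\nu_L$.

By F\"ollmer's inequality \cite[Prop.~1]{Leh}, the relative entropy of the laws of these two inputs is at most $\frac12\E\|f\|_{L^2}^2$. Relative entropy does not increase under a measurable map.
\end{proof}

We turn to the third claim. The link between entropy dissipation and time reversal is classical for diffusions; see \cite{FW}. We use it in an integrated form, which needs neither a Dirichlet form nor a reversed drift. Put $\CX_L=\Gamma\cap[-L/8,L/8]^3$, and write $\Phi_t=\Phi(t)$.

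\begin{proposition}\label{prop:diss}
Fix an observable $G$ and numbers $T,\eta>0$. There is a constant $C_\eta$ such that the following holds for all large $L$. Let $\Phi$ be the process on $\T_L$ with an initial law $\mu$ of finite entropy, and let $(F^x)_{x\in\CX_L}$ be measurable functions bounded by $1$. Then
\[
\Bigl|\sum_{x\in\CX_L}\E\bigl[G_x(\Phi_0)F^x(\Phi_T)-F^x(\Phi_T)G_x(\Phi_{2T})\bigr]\Bigr|\le\eta L^3+C_\eta\sqrt{L^3\mathcal D}\;,
\]
where $\mathcal D=H(\mu|\nu_L)-H(\mu P^L_{T+1}|\nu_L)$.
\end{proposition}

\begin{proof}
Write $\mu=\rho\,\nu_L$, and let $\P_\nu$ be the joint law of $(\Phi_0,\xi)$ when $\Phi_0$ has law $\nu_L$. Define two probability measures by
\[
\Q=\rho(\Phi_{T+1})\,\P_\nu\;,\qquad\Q'=(P^L_{T+1}\rho)(\Phi_0)\,\P_\nu\;.
\]
Under $\Q$, the path on $[0,T+1]$ is the time reversal of the process started from $\mu$. Under $\Q'$, the noise is white and independent of $\Phi_0$. By reversibility of $\nu_L$, the density of $\mu P^L_{T+1}$ is $P^L_{T+1}\rho$. Hence
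\begin{equation}\label{e:HD}
H(\Q|\Q')=\nu_L(\rho\log\rho)-\nu_L\bigl(P^L_{T+1}\rho\,\log P^L_{T+1}\rho\bigr)=\mathcal D\;.
\end{equation}
Set
\[
A_x=F^x(\Phi_1)\bigl(G_x(\Phi_{T+1})-P_T^LG_x(\Phi_1)\bigr)\;.
\]
Under $\Q$, the pair $(\Phi_{T+1},\Phi_1)$ has the law of $(\Phi_0,\Phi_T)$ for the process started from $\mu$. The sum to be estimated is therefore $\sum_x\E_\Q A_x$.

We now localise $A_x$ under $\Q'$. Let $\CF_1$ be generated by $\Phi_0$ and the noise before time $1$, so that $\E_{\Q'}[A_x|\CF_1]=0$. Fix a large $R$, and let $L$ be much larger than $R$. Let $\bar A_x$ be the conditional expectation of $A_x$ given $\CF_1$ and the noise in $\R\times B_{R+1}(x)$.

This conditional expectation is computed by resampling the noise after time $1$ and outside $B_{R+1}(x)$. Resampling changes neither the solution before time $1$, nor the correctors and coefficients over $B_R(x)$. With $\Omega_x=\Omega_x(T+1,R)$, Corollary~\ref{cor:local} gives
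\begin{equation}\label{e:approx}
|A_x-\bar A_x|\le C_Ge^{-\sqrt R/5}+4\cdot\mathbf 1_{\Omega_x}\;.
\end{equation}
This holds $\Q'$-almost surely, and thus also $\Q$-almost surely.

Split $\CX_L$ into $n\lesssim R^3$ classes, such that points in one class are more than $2R+2$ apart. Within a class and conditionally on $\CF_1$, the $\bar A_x$ are independent, centred and bounded by $2$ under $\Q'$. Hoeffding's lemma within each class and H\"older's inequality across the classes give
\[
\log\E_{\Q'}\exp\Bigl(s\sum_x\bar A_x\Bigr)\le2n|\CX_L|s^2\;,\qquad s\in\R\;.
\]
The same bound holds for the variables $\mathbf 1_{\Omega_x}-\P(\Omega_x)$, which are independent within each class.

The entropy inequality states that $s\,\E_\Q Z\le H(\Q|\Q')+\log\E_{\Q'}e^{sZ}$. We apply it to both sums and optimise over $s$. Combined with \eqref{e:HD} and \eqref{e:approx}, this gives
\[
\Bigl|\sum_x\E_\Q A_x\Bigr|\le|\CX_L|\bigl(C_Ge^{-\sqrt R/5}+4\P(\Omega_0)\bigr)+10\sqrt{2n|\CX_L|\mathcal D}\;.
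\]
By \eqref{e:bad}, the first term is at most $\eta L^3$ once $R$ is large enough.
\end{proof}

It remains to transfer this bound to $\R^3$.

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:general}]
Let $\Phi$ be the process on $\R^3$ with an arbitrary initial law $\pi$. Fix observables $F,G$ and $T>0$, and put
\begin{align*}
\Delta_x(t)&=\E\bigl[G_x(\Phi_t)F_x(\Phi_{t+T})-F_x(\Phi_{t+T})G_x(\Phi_{t+2T})\bigr]\\
&=\pi P_t(G_x\,P_TF_x)-\pi P_{t+T}(F_x\,P_TG_x)\;.
\end{align*}

We first approximate $\Phi$ by a process on $\T_L$. Let $\chi_L$ be a smooth cutoff supported in $(-L/2,L/2)^3$ and equal to $1$ on $\Lambda_L=[-L/4,L/4]^3$. Let $v^L$ solve \eqref{e:v} on $[1,\infty)\times\T_L$, with the coefficients built from $\xi^L$ and with initial value $\chi_Lv(1)$. The field $\Phi^L_1$ is independent of the noise after time $1$. By Lemma~\ref{lem:ident}(ii), $(\Phi_t^L)_{t\ge1}$ is thus a Markov process with semigroup $P^L_t$. Consequently
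\[
h_L(t)=L^{-3}H(\operatorname{Law}\Phi^L_t\,|\,\nu_L)
\]
is non-increasing. By Proposition~\ref{prop:entropy}, $0\le h_L(t)\le C$ for $t\ge3$.

Over $\Lambda_L$, the correctors and coefficients for $\xi^L$ coincide with those for $\xi$. There, we extend $v^L$ by $v$ for $t\le1$, and obtain a solution for all $t>0$. We apply Corollary~\ref{cor:local} and \eqref{e:bad} with $R=L/8$. They show that replacing $\Phi$ by $\Phi^L$ changes $\Delta_x(t)$ by $o(1)$ as $L\to\infty$, uniformly over $x\in\CX_L$, for each fixed $t\ge1$.

Now apply Proposition~\ref{prop:diss} to the law of $\Phi^L_t$, taking $F^x=\pm F_x$ with the sign of $\Delta_x(t)$. For every $t\ge3$ and $\eta>0$, we obtain as $L\to\infty$
\begin{equation}\label{e:key}
\frac1{L^3}\sum_{x\in\CX_L}|\Delta_x(t)|\le\eta+C_\eta\bigl(h_L(t)-h_L(t+T+1)\bigr)^{1/2}+o(1)\;.
\end{equation}

Suppose that $\pi$ is invariant. Then $\Delta_x(t)=\pi(G_xP_TF_x)-\pi(F_xP_TG_x)$ does not depend on $t$. Among the $N$ times $t=3+j(T+1)$ with $0\le j<N$, there is one for which $h_L(t)-h_L(t+T+1)\le C/N$. The upper limit of the left hand side of \eqref{e:key} is therefore at most $\eta+C_\eta\sqrt{C/N}$. Letting $N\to\infty$ and then $\eta\to0$ proves Theorem~\ref{th:general}. If $\pi$ is also periodic, all the $\Delta_x$ are equal and so vanish. This is the first part of Theorem~\ref{th:main}.

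Suppose now only that $\pi$ is periodic, so that $\Delta_x(t)=\Delta_0(t)$ for $x\in\Gamma$. By Helly's theorem, $h_L$ converges pointwise on $[3,\infty)$ along a subsequence. The limit $h$ is bounded and non-increasing, so $h(t)-h(t+T+1)\to0$ as $t\to\infty$. In \eqref{e:key}, send first $L\to\infty$, then $t\to\infty$, then $\eta\to0$. This gives $\Delta_0(t)\to0$.

If $\pi P_{t_n}\to\bar\pi$ with $t_n\to\infty$, the Feller property then yields
\[
\bar\pi(G\,P_TF)=\bar\pi P_T(F\,P_TG)
\]
for all $F$, $G$ and $T$. The choice $F=1$ shows that $\bar\pi$ is invariant. The identity then says that $\bar\pi$ is reversible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If $\pi P_T=\pi$, then $\pi$ is a limit point of $\pi P_t$, and Theorem~\ref{th:main} applies.

Let $\Phi$ be the stationary process with law $\pi$. For an observable $G$, let $\bar G$ be the limit in $L^2(\pi)$ of the averages of $G_x$ over $\CX_L$. We repeat on $\R^3$ the resampling argument that gave \eqref{e:approx}. It shows that $G_x(\Phi_{1+T})$ is approximated in $L^2$, uniformly in $x$, by bounded variables whose conditional law given $\CF_1$ has a finite range of dependence. Hence $\bar G(\Phi_{1+T})$ is $\CF_1$-measurable, and so equals $P_T\bar G(\Phi_1)$.

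It follows that $P_T\bar G$ and $\bar G$ have the same norm in $L^2(\pi)$. By reversibility, $P_T=P_{T/2}^2$ is a nonnegative self-adjoint contraction, so $P_T\bar G=\bar G$. Thus $\bar G(\Phi_{1+T})=\bar G(\Phi_1)$ almost surely.

Countably many of the functions $\bar G$ generate the $\sigma$-algebra of $\Gamma$-invariant sets, modulo $\pi$-null sets. The ergodic component of $\Phi_{1+T}$ is therefore almost surely that of $\Phi_1$. So almost every component is fixed by $P_T$. By the first part and Theorem~\ref{th:main}, it is invariant and reversible.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AKR} S.~Albeverio, Yu.~G.~Kondratiev and M.~R\"ockner. Ergodicity for the stochastic dynamics of quasi-invariant measures with applications to Gibbs states. \emph{J. Funct. Anal.} 149 (1997).

\bibitem{ATW} M.~Arnaudon, A.~Thalmaier and F.-Y.~Wang. Harnack inequality and heat kernel estimates on manifolds with curvature unbounded below. \emph{Bull. Sci. Math.} 130 (2006).

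\bibitem{BD} R.~Bauerschmidt and B.~Dagallier. Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures. \emph{Comm. Pure Appl. Math.} 77 (2024).

\bibitem{BDW} R.~Bauerschmidt, B.~Dagallier and H.~Weber. Holley--Stroock uniqueness method for the $\varphi^4_2$ dynamics. arXiv:2504.08606.

\bibitem{BRW} V.~I.~Bogachev, M.~R\"ockner and F.-Y.~Wang. Invariance implies Gibbsian: some new results. \emph{Comm. Math. Phys.} 248 (2004).

\bibitem{CGW} A.~Chandra, T.~S.~Gunaratnam and H.~Weber. Phase transitions for $\phi^4_3$. \emph{Comm. Math. Phys.} 392 (2022).

\bibitem{DR} H.~Doss and G.~Royer. Processus de diffusion associ\'e aux mesures de Gibbs sur $\R^{\Z^d}$. \emph{Z. Wahrsch. Verw. Gebiete} 46 (1978).

\bibitem{DHYZ} P.~Duch, M.~Hairer, J.~Yi and W.~Zhao. Ergodicity of infinite volume $\Phi^4_3$ at high temperature. arXiv:2508.07776.

\bibitem{FW} H.~F\"ollmer and A.~Wakolbinger. Time reversal of infinite-dimensional diffusions. \emph{Stochastic Process. Appl.} 22 (1986).

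\bibitem{Fri} J.~Fritz. Stationary measures of stochastic gradient systems, infinite lattice models. \emph{Z. Wahrsch. Verw. Gebiete} 59 (1982).

\bibitem{FSS} J.~Fr\"ohlich, B.~Simon and T.~Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50 (1976).

\bibitem{GH19} M.~Gubinelli and M.~Hofmanov\'a. Global solutions to elliptic and parabolic $\Phi^4$ models in Euclidean space. \emph{Comm. Math. Phys.} 368 (2019).

\bibitem{Hai14} M.~Hairer. A theory of regularity structures. \emph{Invent. Math.} 198 (2014).

\bibitem{HL} M.~Hairer and C.~Labb\'e. A simple construction of the continuum parabolic Anderson model on $\R^2$. \emph{Electron. Commun. Probab.} 20 (2015).

\bibitem{HM} M.~Hairer and K.~Matetski. Discretisations of rough stochastic PDEs. \emph{Ann. Probab.} 46 (2018).

\bibitem{HPP} M.~Hairer, E.~Pardoux and A.~Piatnitski. Random homogenisation of a highly oscillatory singular potential. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 1 (2013).

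\bibitem{Hol} R.~Holley. Free energy in a Markovian model of a lattice spin system. \emph{Comm. Math. Phys.} 23 (1971).

\bibitem{HS77} R.~Holley and D.~Stroock. In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state. \emph{Comm. Math. Phys.} 55 (1977).

\bibitem{HS81} R.~Holley and D.~Stroock. Diffusions on an infinite dimensional torus. \emph{J. Funct. Anal.} 42 (1981).

\bibitem{JP} A.~Jagannath and N.~Perkowski. A simple construction of the dynamical $\Phi^4_3$ model. \emph{Trans. Amer. Math. Soc.} 376 (2023).

\bibitem{Leh} J.~Lehec. Representation formula for the entropy and functional inequalities. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 49 (2013).

\bibitem{MoW20} A.~Moinat and H.~Weber. Space-time localisation for the dynamic $\Phi^4_3$ model. \emph{Comm. Pure Appl. Math.} 73 (2020).

\bibitem{MW17} J.-C.~Mourrat and H.~Weber. The dynamic $\Phi^4_3$ model comes down from infinity. \emph{Comm. Math. Phys.} 356 (2017).

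\bibitem{ZZ} R.~Zhu and X.~Zhu. Dirichlet form associated with the $\Phi^4_3$ model. \emph{Electron. J. Probab.} 23 (2018).

\end{thebibliography}

\end{document}
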